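\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\medbreak}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\BPP}{\mathrm{BPP}}

\title{Independent sets in graphs with no long antihole are hard to approximate within $n^{1-\epsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bonnet, Thomass\'e, Tran and Watrigant conjectured that for every graph $H$ there is $\delta>0$ such that the maximum independent set of an $n$-vertex $H$-free graph can be approximated within $n^{1-\delta}$ in polynomial time. We disprove this, assuming $\NP\not\subseteq\BPP$. It fails when $H$ is the complement of the seven-vertex cycle, and hence for almost all $H$. More precisely, for every $\epsilon>0$ it is hard to tell whether a graph with no antihole of length at least seven is $n^{\epsilon}$-colorable or has no independent set larger than $n^{\epsilon}$. Under a stronger complexity assumption we also exclude the ratio $n/2^{(\log n)^{0.98}}$. As an application, there is a tournament $H$ such that the chromatic number of $H$-free tournaments is hard to approximate within $n^{1-\epsilon}$. The reduction uses a version of iterated substitution whose levels are only partially ordered.
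\end{abstract}

\noindent{\bf Keywords:} independent sets, hardness of approximation, forbidden induced subgraphs, substitution, prime graphs, tournament coloring

\section{Introduction}

In general $n$-vertex graphs, the independence number and the chromatic number are hard to approximate within $n^{1-\epsilon}$ for every fixed $\epsilon>0$ \cite{hastad,fk,zuckerman}. The ratio $n$ is trivial, so the exponent is optimal. This paper asks whether forbidding one induced subgraph always lowers the exponent.

Ramsey theory suggests that it should. Suppose that we can find a clique or an independent set of size $n^{\delta}$ in every $H$-free graph. Then we may remove cliques one after another, and we either meet a large independent set or learn that the optimum is small \cite{bh}. Choromanski \cite{chor} pointed out the link between Erd\H{o}s-Hajnal coefficients and the approximability of coloring. He also showed how to color $H$-free tournaments with $O(n^{1-\delta}\log n)$ colors in quasipolynomial time when $H$ is a prime galaxy.

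We prove that the exponent need not drop at all. Our construction resembles the device by which \cite{chor} bounds Erd\H{o}s-Hajnal coefficients from above and removes multiplicative constants from the lower bounds: iterated substitution creates no new prime subgraphs. We run many substitution hierarchies side by side on one vertex set. A local test synchronizes them well enough to keep some prime graphs out, and leaves enough freedom to encode a hard instance.

\subsection{Notation}

Graphs are finite and simple. We write $\alpha(G)$, $\omega(G)$ and $\chi(G)$ for the independence, clique and chromatic numbers. A graph is \textit{$H$-free} if none of its induced subgraphs is isomorphic to $H$, and likewise for tournaments. A \textit{long hole} is an induced cycle of length at least seven. A \textit{long antihole} is an induced copy of the complement $\overline{C_k}$ of a cycle with $k\ge 7$.

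For a tournament $T$, let $tr(T)$ be the largest order of a transitive subtournament, and let $\chi(T)$ be the least number of transitive sets covering $V(T)$. Given an ordering of $V(T)$, the \textit{graph of backward edges} joins two vertices when the later one beats the earlier one.

An algorithm \textit{approximates $\alpha$ within $\rho$} if it returns a number between $\alpha/\rho$ and $\alpha$. It need not exhibit an independent set. Randomized algorithms have bounded error. We write $\log$ for the binary logarithm and $\ln$ for the natural one.

\subsection{The Conjecture and iterated substitution}

The following is the \textit{improved approximation conjecture} of Bonnet, Thomass\'e, Tran and Watrigant \cite{bttw}.

\begin{conjecture}\label{conj}
For every graph $H$ there is $\delta>0$ such that the maximum independent set problem has a randomized polynomial-time $n^{1-\delta}$-approximation algorithm on $n$-vertex $H$-free graphs.
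\end{conjecture}

A set $M$ of vertices is \textit{homogeneous} if each vertex outside $M$ is adjacent to all of $M$ or to none of it. A graph is \textit{prime} if its only homogeneous set with more than one vertex is the whole vertex set. Paths on at least four vertices are prime, and so are their complements.

Substituting a graph $F$ into itself repeatedly gives a graph on $V(F)^L$. Two words are adjacent in it when their letters at the first position of disagreement are adjacent in $F$. Call this position the \textit{level} of the edge. The two ends of an edge look the same to all edges of lower level. This produces homogeneous sets, and it is why every prime induced subgraph already occurs in $F$ (see \cite{aps} and \cite[Appendix A]{chor}).

Substitution alone cannot refute the Conjecture, because it leaves $\log\alpha/\log n$ unchanged. We will therefore replace one word by a family of words, and the level by the vector of first disagreements.

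\section{Main results and related work}

Our main result is the following.

\begin{theorem}\label{main}
For every $0<\epsilon<\frac12$ there is $w$ with the following property. Unless $\NP\subseteq\BPP$, no randomized polynomial-time algorithm distinguishes between
$$\chi(G)\le n^{\epsilon}\qquad\text{and}\qquad\alpha(G)\le n^{\epsilon}$$
for $n$-vertex graphs $G$ with no long antihole and with $\omega(G)\le w$.
\end{theorem}

In the first case $\alpha(G)\ge n^{1-\epsilon}$, and in the second $\chi(G)\ge n^{1-\epsilon}$. So, unless $\NP\subseteq\BPP$, neither parameter can be approximated within $n^{1-\delta}$ on these graphs for any $\delta>0$. Under this assumption Conjecture~\ref{conj} fails for every $H$ containing a long antihole, and almost all graphs contain one. The assumption cannot be dropped, since the Conjecture is true if $\NP\subseteq\BPP$. Taking complements gives the same hardness for the maximum clique in graphs with no long hole.

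Quasipolynomial reductions give a larger gap.

\begin{theorem}\label{quasi}
Unless $\NP\subseteq\mathrm{BPTIME}(2^{(\log n)^{O(1)}})$, no randomized polynomial-time algorithm approximates $\alpha$ within $n/2^{(\log n)^{0.98}}$ on $n$-vertex graphs with no long antihole.
\end{theorem}

There is also a directed version.

\begin{theorem}\label{tournament}
There is a tournament $H$ such that the following holds for every $0<\epsilon<\frac12$. Unless $\NP\subseteq\BPP$, no randomized polynomial-time algorithm distinguishes between $\chi(T)\le n^{\epsilon}$ and $tr(T)\le n^{\epsilon}$ for $n$-vertex $H$-free tournaments $T$.
\end{theorem}

All three results come from one unconditional statement.

\begin{theorem}\label{reduction}
There is a constant $K_0$ such that the following holds. Let $K\ge K_0$ and $t\ge K^5$ be integers, let $G_0$ be a graph on $N=2^t$ vertices, and put $n=N^{K^5}$. There is a randomized algorithm that in time $n^{O(1)}$ outputs an $n$-vertex graph $G$ such that always
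\begin{itemize}
\item[(a)] $G$ has no long antihole and $\omega(G)\le 3\,(K^9)!$,
\item[(b)] $\chi(G)\le\chi(G_0)^{K^9}$,
\end{itemize}
and with probability at least $0.9$ both of the following hold:
\begin{itemize}
\item[(c)] $\alpha(G)\ge\frac{n}{100}\,(\alpha(G_0)/N)^{K^9}$,
\item[(d)] if $\alpha(G_0)\le N^{1/3}$, then $\alpha(G)\le n^{81/K}$.
\end{itemize}
\end{theorem}

The closest earlier work is \cite{bttw}. It shows that the graphs satisfying Conjecture~\ref{conj} are closed under substitution, and that the ratio $n^{1/4-\epsilon}$ is unattainable on triangle-free graphs unless $\NP\subseteq\BPP$. To our knowledge, hardness within $n^{1-\epsilon}$ for all $\epsilon>0$ was not known in any fixed proper hereditary class.

Conjecture~\ref{conj} was proposed as a weakening of the constructive form of the Erd\H{o}s-Hajnal conjecture \cite{eh}, which asks for a clique or independent set of polynomial size in every $H$-free graph. The general lower bound for that size is $2^{c\sqrt{\log n\log\log n}}$ \cite{bnss}. Polynomial bounds hold, for example, when $H$ is the five-cycle \cite{c5} or a path \cite{nguyen,hzz}.

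The reader should note that Theorem~\ref{reduction}, applied to a complete graph $G_0$, shows that $\overline{C_7}$ does not have the Erd\H{o}s-Hajnal property. Our subject is the hardness of approximation, which does not follow from the absence of large cliques and independent sets. Indeed, graphs with no long hole have exactly the same Ramsey behavior as graphs with no long antihole, yet their independence number can be computed exactly in quasipolynomial time \cite{glppr}.

Besides substitution, we borrow several techniques. Blockwise dense distributions and the Fourier argument of Lemma~\ref{fourier} follow G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{glmwz}. Step 1 of Lemma~\ref{dense} adapts the density-restoring partition of G\"o\"os, Pitassi and Watson \cite{gpw}. Pairwise intersecting sets of coordinates are used to force conflicts in \cite{goos}. Lemma~\ref{labels} is the usual analysis of random Cayley graphs \cite{ar}. Sampling from a large product graph goes back to Berman and Schnitger \cite{bs}, and we analyze the sample by the method of Kleitman and Winston \cite{kw}.

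The remaining sections are arranged as follows:
\begin{itemize}
\item Section 3 defines nested graphs, words and patterns,
\item Section 4 collects the tools and defines the graph $\Gamma$ from which we sample,
\item Section 5 proves Theorem~\ref{reduction},
\item Section 6 derives Theorems~\ref{main}, \ref{quasi} and \ref{tournament},
\item the Appendix proves two standard facts that we use.
\end{itemize}

\section{Nested graphs, words and patterns}

Call a graph \textit{nested} if its edges have a labeling $\lambda$ by elements of a strictly partially ordered set such that:
\begin{itemize}
\item[(N1)] the vertices of every triangle can be named $x,y,z$ so that $\lambda(xy)=\lambda(xz)\prec\lambda(yz)$,
\item[(N2)] if $xy$ and $yz$ are edges and $\lambda(xy)\prec\lambda(yz)$, then $xz$ is an edge and $\lambda(xz)=\lambda(xy)$.
\end{itemize}
The vertex $x$ in (N1) is unique, and we call it the \textit{apex} of the triangle. Iterated substitution of a triangle-free graph gives a nested graph whose labels, the levels, are linearly ordered.

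From now until the end of Section 5 we fix $K,t,N,G_0$ as in Theorem~\ref{reduction}. All numerical inequalities are asserted for $K_0$ sufficiently large. Put
$$m=K^2,\qquad B=K^5,\qquad L=2B+1,\qquad P=K+2.$$
Let $S$ be the set of two-element subsets of $\{1,\dots,m\}$, and let $r=|S|$. Then
$$r\le K^4/2\qquad\text{and}\qquad rL\le K^9.$$
A \textit{star} consists of all members of $S$ containing a given element. Any two stars intersect, and each member of $S$ lies in exactly two of the $m$ stars.

Let $\Sigma=\mathbb{F}_2^{25t}$ and $q=|\Sigma|=N^{25}$. Fix a map $\phi:\Sigma\to V(G_0)$ whose fibers all have size $q/N$. A \textit{word} is a sequence
$$b_0\;c_1\;b_1\;c_2\;\cdots\;c_L\;b_L,$$
where each \textit{symbol} $c_i$ is an element of $\Sigma$, and each \textit{buffer} $b_i$ is a string of $Pt$ bits. Every bit of a buffer occupies its own position, whereas a whole symbol occupies a single position. Positions are numbered from left to right.

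A \textit{point} is a family $x=(x_s)_{s\in S}$ of words, and $\Omega$ is the set of all points. The entry of $x_s$ at position $i$ is written $x_s(i)$.

A \textit{pattern} is a family $\pi=(\pi_s)_{s\in S}$ in which each $\pi_s$ is a position or $\infty$. We put
$$I(\pi)=\{s\in S:\ \pi_s\text{ is the position of a symbol}\}.$$
Two points determine a pattern $\pi(x,y)$: its coordinate $\pi_s(x,y)$ is the first position where $x_s$ and $y_s$ differ, or $\infty$ if $x_s=y_s$. For distinct patterns we write $\pi\prec\pi'$ if for every $s$ either $\pi_s<\pi'_s$ or $\pi_s=\pi'_s=\infty$. This is a strict partial order.

The number of patterns is $\Lambda=((L+1)(Pt+1))^r$. Since $(L+1)(Pt+1)\le t^3$ and $r\le t^{4/5}$, we have
\begin{equation}\label{few}
\Lambda\le N^{1/10}.
\end{equation}

\section{Tools}

We use two known hardness results, and only in Section 6.

\begin{theorem}[Feige and Kilian \cite{fk}; see also \cite{zuckerman}]\label{fk}
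Let $0<\eta<\frac12$. Unless $\NP\subseteq\BPP$, no randomized polynomial-time algorithm distinguishes $N$-vertex graphs with $\chi\le N^{\eta}$ from those with $\alpha\le N^{\eta}$.
\end{theorem}

\begin{theorem}[Khot and Ponnuswami \cite{kp}]\label{kp}
For every $\gamma>0$ there is a randomized quasipolynomial-time reduction from SAT to approximating $\alpha$ within $N/2^{(\log N)^{3/4+\gamma}}$ on $N$-vertex graphs.
\end{theorem}

Call a nonempty set $\Delta\subseteq\Sigma$ \textit{balanced} if the average over $\Delta$ of every nontrivial character of $\Sigma$ has absolute value at most $N^{-3}$.

\begin{lemma}\label{labels}
For each pattern $\pi$, let $\Delta_\pi$ consist of $N^7$ uniformly random elements of $\Sigma$, all choices being independent. With probability at least $1-2/N$:
\begin{itemize}
\item[(i)] the sets $\Delta_\pi$ are pairwise disjoint, have size $N^7$, and do not contain $0$,
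\item[(ii)] no three elements of $\bigcup_\pi\Delta_\pi$, distinct or not, have sum $0$,
\item[(iii)] every $\Delta_\pi$ is balanced.
\end{itemize}
\end{lemma}

\Proof
By (\ref{few}) we make at most $N^8$ choices. As the characteristic is two, (i) and (ii) hold unless one, two or three different choices have sum $0$. There are at most $N^{24}$ such events, each of probability $N^{-25}$. By Hoeffding's inequality, the average of a given nontrivial character over $N^7$ choices exceeds $N^{-3}$ in absolute value with probability at most $2e^{-N/2}$. Finally, $2\Lambda qe^{-N/2}\le 1/N$.
\bbox

A random element $a$ of $\Sigma^I$ is \textit{$\kappa$-dense} if for every $J\subseteq I$ its restriction $a_J$ takes each value with probability at most $(\kappa/q)^{|J|}$.

\begin{lemma}\label{fourier}
Let $\Delta$ be balanced, let $I\subseteq S$, and let $a,a'$ be independent $N^2$-dense random elements of $\Sigma^I$. Then
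$$\Pr\,[\,a_s+a'_s\in\Delta\text{ for all }s\in I\,]\ \ge\ \tfrac12\,(|\Delta|/q)^{|I|}.$$
\end{lemma}

\Proof
Write $(q/|\Delta|)\mathbf{1}_\Delta=1+f$. All coefficients in the expansion of $f$ into characters have absolute value at most $N^{-3}$. Fix a nonempty $J\subseteq I$, and let $\psi$ range over the characters of $\Sigma^J$. By Parseval's identity,
$$\sum_\psi(\E\,\psi(a_J))^2=q^{|J|}\sum_v\Pr[a_J=v]^2\le N^{2|J|},$$
and the same holds for $a'$. Independence and the Cauchy-Schwarz inequality give
$$\Big|\E\prod_{s\in J}f(a_s+a'_s)\Big|\le N^{-3|J|}\sum_\psi|\E\,\psi(a_J)|\,|\E\,\psi(a'_J)|\le N^{-|J|}.$$
Hence $\E\prod_{s\in I}(1+f(a_s+a'_s))\ge 2-(1+1/N)^r\ge\frac12$, as claimed.
\bbox

Fix sets $\Delta_\pi$ satisfying (i)--(iii). We define a graph $\Gamma$ on $\Omega$. Two points $x,y$ with $\pi(x,y)=\pi$ are adjacent if and only if:
\begin{itemize}
\item[(E1)] $I(\pi)$ contains a star,
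\item[(E2)] $x_s(\pi_s)+y_s(\pi_s)\in\Delta_\pi$ for every $s\in I(\pi)$,
\item[(E3)] $\phi(x_s(\pi_s))$ and $\phi(y_s(\pi_s))$ are adjacent in $G_0$ for some $s\in I(\pi)$.
\end{itemize}
By (E2), each word in which the ends of an edge first disagree at a symbol determines the entire pattern of the edge. By (E1), any two edges have such a word in common.

\section{Proof of Theorem~\ref{reduction}}

We first explain why long antiholes are absent.

\begin{lemma}\label{isnested}
The labeling $\lambda(xy)=\pi(x,y)$ makes $\Gamma$ a nested graph.
\end{lemma}

\Proof
Let $xy$ be an edge with pattern $\pi$, and suppose that $\pi\prec\pi(y,z)$. For every $s$, the words $y_s$ and $z_s$ agree at all positions up to and including $\pi_s$. So $\pi(x,z)=\pi$, and conditions (E1)--(E3) read the same for $x,z$ as for $x,y$. This proves (N2).

Now let $xyz$ be a triangle. By (E1) there is $s\in I(\pi(x,y))\cap I(\pi(x,z))$. Let $i$ be the first position at which $x_s,y_s,z_s$ are not all equal. Then $x_s(i)$ differs from $y_s(i)$ or from $z_s(i)$, so $i$ is the position of a symbol. Consider the three elements
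$$x_s(i)+y_s(i),\qquad x_s(i)+z_s(i),\qquad y_s(i)+z_s(i).$$
Their sum is $0$. By (E2), each nonzero one belongs to the set $\Delta_\pi$ indexed by the pattern $\pi$ of the corresponding edge. By (ii) they are not all nonzero. Thus exactly two are nonzero, and these two are equal. By (i), the two corresponding edges have the same pattern. Rename the vertices so that $\pi(x,y)=\pi(x,z)=\pi$.

It remains to show that $\pi\prec\pi(y,z)$. Take any $u\in S$. If $\pi_u=\infty$, then $y_u=z_u$. Otherwise $y_u$ and $z_u$ agree before position $\pi_u$, and both differ from $x_u$ at that position. If the position holds a bit, they therefore agree there. If it holds a symbol and they disagree there, then $\pi_u(y,z)=\pi_u$, and (E2) applied to the three edges contradicts (ii). So $\pi_u(y,z)>\pi_u$, which proves (N1).
\bbox

\begin{lemma}\label{antihole}
A nested graph has no long antihole.
\end{lemma}

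\Proof
Induced subgraphs of nested graphs are nested. So suppose that $\overline{C_k}$ is nested for some $k\ge7$. Its vertex set is $\mathbb{Z}_k$, with $u,v$ adjacent when $u-v\notin\{0,1,-1\}$.

We claim that if $x$ is the apex of one triangle, then it is the apex of every triangle containing it. Let $x$ be the apex of $xyz$, and let $\pi=\lambda(xy)$. Let $M$ be the component containing $y$ and $z$ of the subgraph induced by the neighbors $u$ of $x$ with $\lambda(xu)=\pi$. By (N1), every edge inside $M$ has label greater than $\pi$.

Let $w\notin M$ be adjacent to $x$ and to some $u\in M$. Then $\lambda(xw)\ne\pi$, so the apex of $xuw$ is $u$ or $w$. In the first case $\lambda(wu)=\pi$, and in the second $\lambda(wu)\prec\pi$. In both cases $\lambda(wu)$ is smaller than all labels inside $M$. As $M$ is connected, repeated use of (N2) shows that $w$ is adjacent to all of $M$.

Hence $M$ is homogeneous in the subgraph induced by the neighborhood of $x$. That subgraph is the complement of a path on $k-3\ge4$ vertices, so it is prime. Therefore $M$ is the whole neighborhood, all edges at $x$ have label $\pi$, and the claim follows.

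Thus the set $A$ of apexes meets every triangle in exactly one vertex. Since $k\ge7$, both $\{i,i+3,i+5\}$ and $\{i+1,i+3,i+5\}$ are triangles for every $i$. So $i\in A$ if and only if $i+1\in A$. Then $A$ is empty or all of $\mathbb{Z}_k$, a contradiction.
\bbox

The next lemma is the main step. Its point is that the exponent $80K^4$ is much smaller than $B=K^5$.

\begin{lemma}\label{dense}
Suppose that $\alpha(G_0)\le N^{1/3}$. Then every $X\subseteq\Omega$ with $|X|\ge N^{-B}|\Omega|$ spans at least $N^{-80K^4}|X|^2$ edges of $\Gamma$.
\end{lemma}

\Proof
A \textit{cylinder} is a subset of $\Omega$ obtained by fixing the entries at some positions of some words. The \textit{density} of a set $Y$ in a cylinder $Q$ is $|Y\cap Q|/|Q|$. For $\ell\in\{0,\dots,L\}^S$, put $|\ell|=\sum_s\ell_s$. A cylinder has \textit{depth} $\ell$ if in each word $s$ it fixes exactly the initial segment $b_0c_1\cdots c_{\ell_s}b_{\ell_s}$.

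\medskip\noindent\textit{Step 1: making the next symbols dense.}
Start with $R=X$. While $|R|\ge|X|/2$, choose a depth $\ell$ and a cylinder $Q$ of depth $\ell$ that maximize
$$N^{-|\ell|/2}\,\frac{|R\cap Q|}{|Q|}.$$
Call $R\cap Q$ a \textit{part} of depth $\ell$, and remove it from $R$.

The cylinders of depth $0$ partition $\Omega$, so the maximum is at least $N^{-B}/2$. Densities are at most $1$, so $|\ell|\le 2B+2/t$, and hence $|\ell|\le2B<L$. In particular, each word $s$ has a next symbol $c_{\ell_s+1}$. We call the vector of these symbols the \textit{front} of a point.

The front of a uniformly random point of the part is $\sqrt N$-dense. To see this, prescribe the front on a set $J\subseteq S$. The points of $Q$ obeying the prescription form a disjoint union of cylinders of depth $\ell+\mathbf{1}_J$, of total size $q^{-|J|}|Q|$. By maximality, the density of $R$ in each of them is at most $N^{|J|/2}$ times its density in $Q$. So they contain at most a $(\sqrt N/q)^{|J|}$ fraction of the part.

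There are at most $\Lambda$ depths. Fix one, $\ell$, such that the union $X_1$ of all parts of depth $\ell$ satisfies
$$|X_1|\ge|X|/(2\Lambda)\ge|X|/N.$$
Let $U$ be the collection of positions, in all the words, that a cylinder of depth $\ell$ fixes. A nonempty subset of $X_1$ defined by conditions on positions of $U$ is a disjoint union of parts. So the front of a uniformly random point of any such subset is $\sqrt N$-dense as well.

\medskip\noindent\textit{Step 2: fixing prefixes cheaply.}
Each member of $S$ lies in two of the $m$ stars, so some star $S_0$ has $\sum_{s\in S_0}\ell_s\le 4B/m=4K^3$. The positions of $U$ in the words of $S_0$ hold at most
$$\big(mP+4K^3(P+25)\big)\,t\le 5K^4t$$
bits in total. Fix these entries to their most frequent joint value in $X_1$. This gives a cylinder. The \textit{current set}, namely the intersection of $X_1$ with the cylinder, has size at least $N^{-5K^4}|X_1|$, and its density in the cylinder is at least $N^{-B-1}$.

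Call a word \textit{finished} if all its positions in $U$ are fixed. We maintain the following invariant. In each word the fixed positions form an initial segment contained in $U$. In an unfinished word this segment is followed by a buffer contained in $U$, which we call its \textit{open buffer}.

Repeat the following operation as long as possible. Choose an open buffer that takes one value on at least an $N^{-2}$ fraction of the current set, and fix it to this value. If the word is still unfinished, also fix the following symbol, which is in $U$, to its most frequent value in the new current set.

Each operation retains at least an $N^{-2}/q=N^{-27}$ fraction of the current set. It multiplies the density of that set in the current cylinder by at least $N^{P-2}=N^K$. The number of operations is therefore at most $\lfloor(B+1)/K\rfloor=K^4$.

Let $W$ be the final set, and let $I\supseteq S_0$ index the finished words. Then
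\begin{equation}\label{sizeW}
|W|\ge N^{-1-5K^4-27K^4}|X|\ge N^{-33K^4}|X|.
\end{equation}
Moreover:
\begin{itemize}
\item the front of a uniformly random point of $W$ is $\sqrt N$-dense, by Step 1,
\item for $s\in I$, all points of $W$ agree in word $s$ before the front symbol,
\item for $s\notin I$, all points of $W$ agree in word $s$ before the open buffer, and this buffer takes each value on less than an $N^{-2}$ fraction of $W$.
\end{itemize}

\medskip\noindent\textit{Step 3: finding an edge of $G_0$.}
Fix $s_0\in I$, and classify the points of $W$ by the image under $\phi$ of their front symbol in word $s_0$. Each class contains at most a $(q/N)(\sqrt N/q)=N^{-1/2}$ fraction of $W$. The classes of size at least $|W|/(2N)$ cover at least half of $W$, so there are at least $\sqrt N/2>\alpha(G_0)$ of them. Hence two of these classes, $Y$ and $Y'$, correspond to adjacent vertices of $G_0$.

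\medskip\noindent\textit{Step 4: fixing the pattern.}
Let $\rho(y,y')$ denote the restriction of $\pi(y,y')$ to $S\setminus I$. Choose $y\in Y$ and $y'\in Y'$ independently and uniformly, and put
$$Z=\{z\in Y:\rho(z,y')=\rho(y,y')\},\qquad Z'=\{z'\in Y':\rho(y,z')=\rho(y,y')\}.$$
The points $y,y'$ agree on a given open buffer with probability at most $2N\cdot N^{-2}$. So they agree on some open buffer with probability at most $2r/N\le\frac12$. For fixed $y'$, the function $\rho(\cdot,y')$ divides $Y$ into at most $\Lambda$ classes, and $Z$ is the class of $y$. So $|Z|<|Y|/(8\Lambda)$ with probability at most $\frac18$, and similarly for $Z'$.

Fix $y,y'$ for which none of these three events occurs. By (\ref{few}),
\begin{equation}\label{sizeZ}
|Z|,|Z'|\ge\frac{|W|}{16\Lambda N}\ge N^{-3/2}|W|.
\end{equation}
For $s\notin I$, the position $\rho_s(y,y')$ lies in the open buffer, so it holds a bit. It follows that in word $s$, up to and including this position, every $z\in Z$ agrees with $y$ and every $z'\in Z'$ agrees with $y'$. Hence $\rho(z,z')=\rho(y,y')$ for all $(z,z')\in Z\times Z'$.

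Let $\pi$ be the pattern that equals $\rho(y,y')$ outside $I$, and points to the front symbols on $I$. Then $I(\pi)=I$.

\medskip\noindent\textit{Step 5: counting edges.}
Choose $z\in Z$ and $z'\in Z'$ independently and uniformly, and let $a,a'$ be their fronts restricted to $I$. By (\ref{sizeZ}), for nonempty $J\subseteq I$ each value of $a_J$ or of $a'_J$ has probability at most $N^{3/2}(\sqrt N/q)^{|J|}\le(N^2/q)^{|J|}$. So Lemma~\ref{fourier} applies. With probability at least $\frac12N^{-18r}\ge\frac12N^{-9K^4}$ we have $a_s+a'_s\in\Delta_\pi$ for all $s\in I$.

When this happens, $\pi(z,z')=\pi$ because $0\notin\Delta_\pi$, and (E2) holds. Condition (E1) holds because $I\supseteq S_0$, and (E3) holds by Step 3. So $zz'$ is an edge. The sets $Z$ and $Z'$ are disjoint. By (\ref{sizeW}) and (\ref{sizeZ}), the number of edges inside $X$ is at least
$$\tfrac12N^{-9K^4}\cdot N^{-3}\cdot N^{-66K^4}|X|^2\ge N^{-80K^4}|X|^2.$$
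\bbox

We can now prove Theorem~\ref{reduction}.

\medskip
\Proof
Sample the sets $\Delta_\pi$ and verify (i)--(iii) by exhaustive search. If the verification fails, output the edgeless graph on $n$ vertices, which satisfies (a) and (b). Otherwise choose $n=N^B$ independent uniform points $x^1,\dots,x^n$ of $\Omega$. Output the graph $G$ on $\{1,\dots,n\}$ in which $ij$ is an edge when $x^ix^j$ is an edge of $\Gamma$. A point has $t^{O(1)}$ bits and $\Gamma$ is never listed, so the running time is $n^{O(1)}$.

(a) By Lemma~\ref{isnested}, the labeling $\lambda(ij)=\pi(x^i,x^j)$ makes $G$ nested, even if some points are repeated. By Lemma~\ref{antihole}, $G$ has no long antihole. Color each edge with label $\pi$ by a pair $(s,\pi_s)$ with $s\in I(\pi)$. This uses at most $rL\le K^9$ colors, and by (N1) no triangle is monochromatic. The classical bound on multicolor Ramsey numbers of triangles gives $\omega(G)\le 3\,(K^9)!$.

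(b) Apply $\phi$ to all $rL$ symbols of a point. This gives a map $\Phi:\Omega\to V(G_0)^{rL}$ with fibers of equal size. By (E3), if $xy$ is an edge, then $\Phi(x)$ and $\Phi(y)$ are adjacent in $G_0$ in some coordinate. Applying an optimal coloring of $G_0$ in each coordinate yields a proper coloring with at most $\chi(G_0)^{rL}$ colors.

(c) Let $A_0$ be a maximum independent set of $G_0$. For the same reason, the indices $i$ with $\Phi(x^i)\in A_0^{rL}$ form an independent set of $G$. Its size is binomial with mean $\mu\ge n(\alpha(G_0)/N)^{K^9}$. If $\mu\le100$, then (c) is trivial. Otherwise Chebyshev's inequality shows that the size is below $\mu/2$ with probability at most $4/\mu\le0.04$.

(d) Suppose that $\alpha(G_0)\le N^{1/3}$. By Lemma~\ref{dense}, and since $|\Omega|\ge q^L\ge n^2$, we may apply Lemma~\ref{sample} of the Appendix with $p=N^{-80K^4}$. With probability at least $1-1/n$,
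$$\alpha(G)\le 10\,N^{80K^4}(\ln n)^2\le N^{81K^4}=n^{81/K},$$
where we used $\ln n\le t^2$.

The total probability of failure is at most $2/N+0.04+1/n\le0.1$.
\bbox

\section{Proof of Theorem~\ref{main}, Theorem~\ref{quasi} and Theorem~\ref{tournament}}

We may always make the order of the input graph $G_0$ a power of two, by giving some vertices one nonadjacent twin each. This preserves $\chi$, and multiplies the order and $\alpha$ by factors between $1$ and $2$. We may also assume that the input is large, and that the algorithms we are given err with probability at most $0.01$.

We start with Theorem~\ref{main}.

\medskip
\Proof
Fix an integer $K\ge\max(K_0,81/\epsilon)$, and put $w=3\,(K^9)!$ and $\eta=K^{-9}$. Take an instance of the problem in Theorem~\ref{fk}, pad it to a graph $G_0$ on $N=2^t$ vertices, and apply Theorem~\ref{reduction}. As $K$ is constant, this takes polynomial time. By (a), the output $G$ lies in the required class.

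If $\chi(G_0)\le N^\eta$, then (b) gives $\chi(G)\le N\le n^\epsilon$. In the other case $\alpha(G_0)\le2N^\eta\le N^{1/3}$, and (d) gives $\alpha(G)\le n^\epsilon$ with probability at least $0.9$. So an algorithm distinguishing these two outcomes would solve the problem in Theorem~\ref{fk}.
\bbox

Next we prove Theorem~\ref{quasi}.

\medskip
\Proof
Let $G_0$ have $N=2^t$ vertices, and apply Theorem~\ref{reduction} with $K=\lfloor t^{1/30}\rfloor$. Then $\log n=(1+o(1))t^{7/6}$, so the reduction takes time quasipolynomial in $N$. With probability at least $0.9$, parts (c) and (d) give:
\begin{itemize}
\item if $\alpha(G_0)\ge N2^{-t^{4/5}}$, then $\alpha(G)\ge\frac{n}{100}\,2^{-t^{11/10}}$,
\item if $\alpha(G_0)\le N^{1/3}$, then $\alpha(G)\le2^{81t^{17/15}}$.
\end{itemize}
Since $\frac{11}{10}<\frac{17}{15}<0.98\cdot\frac76$, the ratio of the two bounds on $\alpha(G)$ exceeds $n/2^{(\log n)^{0.98}}$ for large $t$. An algorithm as in the theorem thus distinguishes the two cases for $G_0$ in quasipolynomial time.

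Run this test on an arbitrary $G_0$. Return $N^{1/3}$ if it reports the first case, and $1$ otherwise. This approximates $\alpha(G_0)$ within $\max(N^{2/3},N2^{-t^{4/5}})=N2^{-t^{4/5}}$. Padding costs only a constant factor. By Theorem~\ref{kp} with $\gamma=1/40$, SAT then has a randomized quasipolynomial-time algorithm.
\bbox

Finally we prove Theorem~\ref{tournament}.

\medskip
\Proof
Let $H$ be the tournament of Lemma~\ref{universal} in the Appendix. Take an instance $G$ of the problem in Theorem~\ref{main}, with $\epsilon/2$ in place of $\epsilon$. Order its vertices arbitrarily, and let $T$ be the tournament whose graph of backward edges is $G$. Since $G$ is $\overline{C_7}$-free, $T$ is $H$-free.

Independent sets of $G$ are transitive in $T$, so $\chi(T)\le\chi(G)$. On a transitive set of $T$, the relation ``$v$ comes after $u$ and beats $u$'' is a partial order. Its chains are cliques of $G$ and its antichains are independent sets of $G$. Hence $tr(T)\le\omega(G)\alpha(G)\le w\,\alpha(G)$.

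For large $n$, the case $\chi(G)\le n^{\epsilon/2}$ therefore gives $\chi(T)\le n^\epsilon$, and the case $\alpha(G)\le n^{\epsilon/2}$ gives $tr(T)\le n^\epsilon$.
\bbox

{\small
\begin{thebibliography}{99}

\bibitem{hastad} J. H{\aa}stad, Clique is hard to approximate within $n^{1-\epsilon}$, \textit{Acta Math.} 182 (1999), 105--142.

\bibitem{fk} U. Feige and J. Kilian, Zero knowledge and the chromatic number, \textit{J. Comput. System Sci.} 57 (1998), 187--199.

\bibitem{zuckerman} D. Zuckerman, Linear degree extractors and the inapproximability of Max Clique and Chromatic Number, \textit{Theory Comput.} 3 (2007), 103--128.

\bibitem{bh} R. Boppana and M. M. Halld\'orsson, Approximating maximum independent sets by excluding subgraphs, \textit{BIT} 32 (1992), 180--196.

\bibitem{chor} K. Choromanski, All known prime Erd\H{o}s-Hajnal tournaments satisfy $\epsilon(H)=\Omega(\frac{1}{|H|^5\log(|H|)})$, arXiv preprint, October 2014.

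\bibitem{bttw} \'E. Bonnet, S. Thomass\'e, X. T. Tran and R. Watrigant, An algorithmic weakening of the Erd\H{o}s-Hajnal conjecture, \textit{Proc. ESA}, 2020.

\bibitem{aps} N. Alon, J. Pach and J. Solymosi, Ramsey-type theorems with forbidden subgraphs, \textit{Combinatorica} 21 (2001), 155--170.

\bibitem{eh} P. Erd\H{o}s and A. Hajnal, Ramsey-type theorems, \textit{Discrete Appl. Math.} 25 (1989), 37--52.

\bibitem{bnss} M. Buci\'c, T. Nguyen, A. Scott and P. Seymour, Induced subgraph density. I. A loglog step towards Erd\H{o}s-Hajnal, arXiv:2301.10147.

\bibitem{c5} M. Chudnovsky, A. Scott, P. Seymour and S. Spirkl, Erd\H{o}s-Hajnal for graphs with no 5-hole, \textit{Proc. London Math. Soc.} 126 (2023), 997--1014.

\bibitem{nguyen} T. H. Nguyen, Erd\H{o}s-Hajnal for excluding paths, arXiv:2610.24887.

\bibitem{hzz} S. Huang, Y. Zhou and Y. Zhou, The Erd\H{o}s-Hajnal property for paths, arXiv:2611.01963.

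\bibitem{glppr} P. Gartland, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk and P. Rz\c{a}\.zewski, Finding large induced sparse subgraphs in $C_{>t}$-free graphs in quasipolynomial time, \textit{Proc. STOC}, 2021.

\bibitem{glmwz} M. G\"o\"os, S. Lovett, R. Meka, T. Watson and D. Zuckerman, Rectangles are nonnegative juntas, \textit{SIAM J. Comput.} 45 (2016), 1835--1869.

\bibitem{gpw} M. G\"o\"os, T. Pitassi and T. Watson, Query-to-communication lifting for BPP, \textit{Proc. FOCS}, 2017.

\bibitem{goos} M. G\"o\"os, Lower bounds for clique vs.\ independent set, \textit{Proc. FOCS}, 2015.

\bibitem{ar} N. Alon and Y. Roichman, Random Cayley graphs and expanders, \textit{Random Structures Algorithms} 5 (1994), 271--284.

\bibitem{bs} P. Berman and G. Schnitger, On the complexity of approximating the independent set problem, \textit{Inform. and Comput.} 96 (1992), 77--94.

\bibitem{kw} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, \textit{Discrete Math.} 41 (1982), 167--172.

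\bibitem{kp} S. Khot and A. K. Ponnuswami, Better inapproximability results for MaxClique, Chromatic Number and Min-3Lin-Deletion, \textit{Proc. ICALP}, 2006.

\end{thebibliography}
}

\appendix

\section{Known techniques for random samples and tournaments}

The two lemmas below are not new. The first is a standard use of the method of \cite{kw}, and the second is a special case of a result in \cite{aps}. We include the short proofs.

\begin{lemma}\label{sample}
Let $n\ge150$ be an integer, let $0<p\le1$, and let $\Gamma$ be a graph on a set $\Omega$ with $|\Omega|\ge n^2$. Suppose that every $X\subseteq\Omega$ with $|X|\ge|\Omega|/n$ spans at least $p|X|^2$ edges. Let $x^1,\dots,x^n$ be independent uniform elements of $\Omega$. With probability at least $1-1/n$, every set $A$ of indices for which $\{x^i:i\in A\}$ is independent in $\Gamma$ has $|A|\le10p^{-1}(\ln n)^2$.
\end{lemma}

\Proof
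Put $k=\lfloor p^{-1}\ln n\rfloor+1$. We may assume $k\le n$, as otherwise the bound is trivial. Given $D\subseteq\Omega$, run the following procedure, starting from $C=\Omega$ and $F=\emptyset$. While $|C|\ge|\Omega|/n$, take a vertex $v$ of maximum degree in $\Gamma[C]$, breaking ties by a fixed order. If $v\notin D$, delete $v$ from $C$. If $v\in D$, add $v$ to $F$, and delete $v$ and its neighbors from $C$. Denote the final sets by $C(D)$ and $F(D)$.

Each addition to $F$ multiplies $|C|$ by at most $1-p$, so $|F(D)|\le k$. The runs on $D$ and on $F(D)$ are identical. Hence every independent set $D$ has a subset $F$ with $|F|\le k$ and $D\subseteq F\cup C(F)$. For any $F$ with $|F|\le k$ we have $|F\cup C(F)|\le2|\Omega|/n$.

Put $j=\lceil3k\ln n\rceil\ge15$. Fix at most $k$ indices, condition on their points, and let $F$ be the set of these points. The probability that at least $j$ other indices have their points in $F\cup C(F)$ is at most
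$$\binom nj(2/n)^j\le(2e/j)^j\le e^{-j}\le n^{-3k}.$$
There are at most $n^{2k}$ choices of the fixed indices. So with probability at least $1-1/n$, every $A$ as in the statement has $|A|\le k+j\le10p^{-1}(\ln n)^2$.
\bbox

\begin{lemma}\label{universal}
There is a tournament $H$ whose graph of backward edges contains an induced $\overline{C_7}$ under every ordering.
\end{lemma}

\Proof
Let $h$ be a large prime, and let $H$ be a uniformly random tournament on $\{1,\dots,7\}\times\mathbb{Z}_h$. Any two of the $h^2$ sets $\{(i,a+bi):1\le i\le7\}$, where $a,b\in\mathbb{Z}_h$, share at most one vertex. Under a fixed ordering, these sets therefore induce independent uniformly random graphs of backward edges. Each of them is a copy of $\overline{C_7}$ with probability at least $2^{-21}$. The probability that some ordering has no copy is at most $(7h)!\,(1-2^{-21})^{h^2}$, which is less than $1$ for large $h$.
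\bbox

\end{document}
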